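\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Lat}{\mathcal L}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\lk}{\leftrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Order isomorphisms on lattices of algebraically closed subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all order isomorphisms between the lattices of relatively
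algebraically closed subfields of two field extensions of
transcendence degree at least three: each is induced by an isomorphism
of the perfect closures. This was known from degree five onwards, and
it is false in degree two. We also classify the embeddings of the
underlying geometries, where a second type of map appears. The main
tool is a uniqueness theorem, valid in every characteristic, for
multiplicative maps which keep $x$ and $1-x$ algebraically dependent.
As a further application, we show that rational Milnor $K$-theory
determines the perfect closure of every field of Kronecker dimension at
least two. This bound is also optimal.
\end{abstract}

\section{Introduction}
Many structures can be recovered from nothing more than a natural
partial order attached to them. For a field extension $K/k$, such an
order is given by the lattice $\Lat(K/k)$ of intermediate fields which
are algebraically closed in $K$. It records which elements are
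algebraically dependent, and forgets the equations they satisfy. One
may ask whether every order isomorphism between two such lattices comes
from an isomorphism of fields, up to purely inseparable extensions.

In transcendence degree two the answer is negative, since the subfields
of degree one may be permuted at will. Evans and Hrushovski \cite{EH2}
gave a positive answer for algebraically closed fields in transcendence
degree at least five, and Gismatullin \cite{Gis} extended it to
arbitrary fields under the same bound. The bound is built into their
method, which recognizes a field through a configuration of rank five.
To the best of our knowledge, degrees three and four have remained
open. We settle them for all fields (Theorem \ref{Thm_Bij}).

Our plan has a parallel in the work of Artstein-Avidan, Florentin and
Milman \cite{AFM} on convex functions. They restrict an order
isomorphism to a family of extremal elements, and obtain a point map.
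They show that this map preserves sufficiently many lines, though
possibly not all, and then determine it by a local form of the
fundamental theorem of projective geometry, gluing the answer from
overlapping simplices. For us the extremal elements are the subfields
of transcendence degree one, and the simplices are algebraically
independent triples. On each triple the map is described by
Hrushovski's group configuration theorem. Gluing these descriptions
produces a homomorphism from $K^*$ to the points of a one dimensional
algebraic group, taken modulo constants. We call the homomorphisms
which arise ``Steinberg maps'', as their defining property concerns the
pairs $x,1-x$.

The main difficulty is to show that a Steinberg map preserves lines.
For the multiplicative group, and function fields over algebraically
closed fields of characteristic zero, this was done by Bogomolov and
Tschinkel \cite{BT}. From them we borrow the use of $K^*/k^*$ as both a
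group and a projective space, and the kind of functional equation to
look at. Cadoret and Pirutka \cite{CP} treated dependence preserving
isomorphisms between the groups $K^*/k^*$ of finitely generated regular
extensions in any characteristic; see also \cite{BRT}. Here we have
neither finite generation nor surjectivity, and the target group is
unknown. We therefore solve the equation in another way, by a short
Galois argument. For a use of partial line preservation in a different
reconstruction problem, see \cite{KLOS}.

Section \ref{Sect_Stein} is devoted to Steinberg maps, and Section
\ref{Sect_Back} collects background on the lattices. In Section
\ref{Sect_Main} we classify their isomorphisms, and the embeddings of
their geometries. In Section \ref{Sect_Milnor} we turn to Milnor
$K$-theory. Topaz \cite{Top} used the theorem of Evans, Hrushovski and
Gismatullin to show that $K^M_*(K)\otimes\Q$ determines the perfect
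closure of $K$ when the absolute transcendence degree is at least five.
We prove this for every field with $K_2^M(K)\otimes\Q\neq0$, using only
degrees one and two (Theorem \ref{Thm_Milnor}).

\section{Steinberg maps}\label{Sect_Stein}
Everything in this section grows out of two ways of factoring a
difference:
\begin{equation}\label{Eq_Id}
y\Big(1-\frac xy\Big)=y-x=-(1-y)\Big(1-\frac{1-x}{1-y}\Big).
\end{equation}
The outer expressions involve only multiplication, division and the
operation $z\mapsto1-z$. We will see that a multiplicative map which
respects this operation, merely up to algebraic dependence, is forced
by (\ref{Eq_Id}) to come from an additive one.

\subsection{Definition and first observations}
Throughout the paper, $k\subsetneq K$ are fields and $k$ is
algebraically closed in $K$. Thus $K^*/k^*$ is torsion free, and for
$x\notin k$ the elements $x,1-x$ are multiplicatively independent
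modulo $k^*$. The perfect closure of $K$ is denoted $K^i$. By
$\kappa\subset\Omega$ we denote algebraically closed fields, and by $p$
their characteristic exponent ($p=1$ in characteristic zero). A {\em
Frobenius power} is a map $z\mapsto z^q$ with $q\in p^\Z$. For
$S\subseteq K$ we write $\cl S$ for the algebraic closure of $k(S)$ in
$K$, and for $S\subseteq\Omega$ the same symbol denotes the algebraic
closure of $\kappa(S)$.

The letters $G,H$ stand for connected one dimensional algebraic groups
over $\kappa$, that is, $\Gm$, $\Ga$ or elliptic curves. Put
\[M_G=G(\Omega)/G(\kappa).\]
For $a\in M_G$, the fields $\kappa(a)$ and $\cl a$ generated by the
coordinates of a representative depend only on $a$. We call $a,b$ {\em
independent} if $\cl{a,b}$ has transcendence degree two over $\kappa$.
An isogeny $H\to G$ induces an additive bijection $M_H\to M_G$ which
preserves the fields $\cl a$. So does a {\em quasi-isogeny}, by which
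we mean a map $\psi\pi^{-1}:M_H\to M_G$, where $\pi:S\to H$ and
$\psi:S\to G$ are isogenies. The group $M_{\Gm}=\Omega^*/\kappa^*$ is
written multiplicatively. It is uniquely divisible, and its
quasi-isogenies are the powers $a\mapsto a^r$ with $r\in\Q^*$.

\begin{defn} A {\em Steinberg map} is a homomorphism
$\theta:K^*\to M_G$ with kernel $k^*$, such that
$\cl{\theta(1-x)}=\cl{\theta(x)}$ for all $x\in K\setminus k$. It is
{\em non-degenerate} if its image contains two independent elements.
\end{defn}

\begin{lem}\label{Lem_Subfield} Let $\theta$ be a non-degenerate
Steinberg map.
\begin{enumerate}
\item Let $W\subseteq M_G$ be a subgroup such that $\theta(x)\in W$
implies $\theta(1-x)\in W$, for $x\notin k$. Then
$\theta^{-1}(W)\cup\{0\}$ is a subfield containing $k$.
\item For $x,x'\notin k$ there is $y$ such that $\theta(y)$ is
independent of each of $\theta(x)$, $\theta(x')$.
\item If $\theta(x),\theta(y)$ are independent, then so are
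$\theta(\frac xy),\theta(\frac{1-x}{1-y})$.
\end{enumerate}
\end{lem}
\noindent{\bf Proof.} The first item follows from $x-y=x(1-y/x)$. It
applies to $W=G(A)/G(\kappa)$ for any algebraically closed
$\kappa\subseteq A\subseteq\Omega$. The choices $A=\cl{\theta(x)}$ and
$A=\cl{\theta(x')}$ give two proper subfields, which cannot cover $K$.
This is the second item. For the third, put $s=x/y$ and
$t=(1-x)/(1-y)$. Then $y=(t-1)/(t-s)$ and $x=sy$, so $x$ and $y$ lie in
the subfield given by $A=\cl{\theta(s),\theta(t)}$. \qed

The next lemma is well known, see \cite[Section 2]{EH1} and \cite{Zie}.

\begin{lem}\label{Lem_Coset} Let $a,b\in M_H$ be independent, and let
$a',b'\in M_G$ satisfy $a'\ne0$ and
\[\cl{a'}\subseteq\cl a,\qquad\cl{b'}\subseteq\cl b,\qquad
\cl{a'-b'}\subseteq\cl{a-b}.\]
Then there is a quasi-isogeny $\varphi$ with $\varphi a=a'$ and
$\varphi b=b'$.
\end{lem}
\noindent{\bf Proof.} Choose representatives, and let $A,B,C\subset
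H\times G$ be the loci over $\kappa$ of $(a,a')$, of $(b,b')$ and of
their difference. They are irreducible curves. By independence
$A-B\subseteq C$, so $A-b_0=C$ for every $b_0\in B(\kappa)$. Hence the
stabilizer of $A$ contains the curve $B-b_0$. Its identity component
$S$ is therefore one dimensional, and $A,B$ are cosets of $S$. The two
projections of $S$ are isogenies, and they define $\varphi$. \qed

\subsection{Line preserving maps}
We need the fundamental theorem of projective geometry for maps which
are not onto (see \cite{Fau}). We include the proof of the version we
use.

\begin{lem}\label{Lem_FTPG} Let $A$ be a commutative $\kappa$-algebra,
and $\theta:K^*\to A^*/\kappa^*$ a homomorphism with kernel $k^*$.
Assume that $1,\theta(x),\theta(1-x)$ are linearly dependent over
$\kappa$ for all $x\notin k$, and that the image of $\theta$ spans a
subspace of dimension at least three. Then there is a unique ring
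homomorphism $\sigma:K\to A$ such that $\sigma(x)$ represents
$\theta(x)$ for all $x\in K^*$.
\end{lem}
\noindent{\bf Proof.} For $x\notin k$, the classes
$1,\theta(x),\theta(1+x)$ are distinct and collinear. So $\theta(x)$
has exactly one representative $\sigma x$ for which $1+\sigma x$
represents $\theta(1+x)$. This proves uniqueness. Since
$\theta(a+b)=\theta(a)\theta(1+b/a)$, the preimage of any linear
subspace of $A$, together with $0$, is an additive subgroup of $K$. Let
$K_x\supset k$ be the subgroup so obtained from
$\kappa+\kappa\,\sigma x$. It is proper. Call $x,y\notin k$ {\em free}
if $1,\sigma x,\sigma y$ are linearly independent, that is, if
$y\notin K_x$. Any two elements of $K\setminus k$ have a common free
partner.

Let $x,y$ be free. The class $\theta(1+x+y)$ lies in the span of
$1+\sigma x,\sigma y$, and in the span of $1+\sigma y,\sigma x$. So it
is represented by $1+\sigma x+\sigma y$. It is also represented by
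$1+\sigma(x+y)$, where $\sigma(x+y)$ is in the span of
$\sigma x,\sigma y$. Hence $\sigma(x+y)=\sigma x+\sigma y$.

For $c\in k$ put $\sigma c=\sigma(x+c)-\sigma x$. This does not depend
on $x\notin k$, because for free $x,y$ we have
$\sigma(x+c)+\sigma y=\sigma x+\sigma(y+c)$. If $a,b\in K$ are not a
free pair, then both lie in some $K_x$, and for $y\notin K_x$,
\[\sigma(a+b)+\sigma y=\sigma(a+b+y)=\sigma a+\sigma(b+y)
=\sigma a+\sigma b+\sigma y.\]
Thus $\sigma$ is additive. For $c\in k^*$, the element $\sigma c$ lies
in $\kappa+\kappa\,\sigma x$ for all $x\notin k$, so it is in $\kappa$.
It is not zero, as $\theta(x+c)\neq\theta(x)$. Also $\sigma1=1$, since
$\sigma1+\sigma x$ is proportional to $1+\sigma x$.

Finally, let $x\notin k$ and $y\ne0$. Then
$\sigma(xy)=\lambda\,\sigma x\,\sigma y$ with $\lambda\in\kappa^*$, and
$\sigma(y+xy)=(1+\lambda\sigma x)\sigma y$ is proportional to
$(1+\sigma x)\sigma y$. So $\lambda=1$. The case $x\in k$ follows by
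additivity. \qed

A power of a line preserving map is rarely line preserving. For
multiplicatively independent $u,u_1\in\Omega^*/\kappa^*$, put
\[E(u,u_1)=\{r\in\Q^*:\ 1,\ u^r,\ u_1^r\ \text{are linearly dependent
over }\kappa\}.\]

\begin{lem}\label{Lem_Exp} The set $E(u,u_1)$ is empty or a coset of
$p^\Z$.
\end{lem}
\noindent{\bf Proof.} It is stable under multiplication by $p^{\pm1}$.
Let $r,\rho$ belong to it. We may assume that $\rho/r=m/n$, where the
integers $m,n$ are non zero in $\kappa$. Choose representatives $z,w$
of $u^r,u_1^r$, and $Z,W$ of $u^\rho,u_1^\rho$, with $z+w=Z+W=1$. Then
$Z^n/z^m$ and $W^n/w^m$ are constants. The derivation $d/dz$ extends to
the separable extension $\kappa(z,Z)$, and
$0=Z'+W'=\frac mn(Z/z-W/w)$. So $u^{\rho-r}=u_1^{\rho-r}$, which gives
$\rho=r$. \qed

\begin{cor}\label{Cor_Frob} Let $\sigma_1,\sigma_2:K\to\Omega$ be field
embeddings with $\sigma_1^{-1}(\kappa)=k$, and let $e\in\Q^*$. If
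$\sigma_2(x)=\sigma_1(x)^e$ in $\Omega^*/\kappa^*$ for all $x\in K^*$,
then $e\in p^\Z$, and $\sigma_2$ is $\sigma_1$ followed by the
Frobenius power $z\mapsto z^e$.
\end{cor}
\noindent{\bf Proof.} For $x\notin k$, both $1$ and $e$ belong to
$E(\sigma_1x,1-\sigma_1x)$, so $e\in p^\Z$. Now apply the uniqueness in
Lemma \ref{Lem_FTPG}. \qed

\subsection{A functional equation}
Let $\theta$ be a Steinberg map, and let $\theta(x),\theta(y)$ be
independent. Put
\begin{equation}\label{Eq_Six}
\begin{gathered}
u=\theta(x),\quad u_1=\theta(1-x),\quad v=\theta(y),\quad
v_1=\theta(1-y),\\
\alpha=\theta\Big(1-\frac xy\Big),\qquad
\beta=\theta\Big(1-\frac{1-x}{1-y}\Big).
\end{gathered}
\end{equation}
By (\ref{Eq_Id}) and Lemma \ref{Lem_Subfield}, these six elements
satisfy the assumptions of the following proposition, which is the
heart of the paper.

\begin{prop}\label{Prop_FE} Let $u,u_1,v,v_1,\alpha,\beta\in M_G$, and
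put $s=u-v$, $t=u_1-v_1$. Assume that $u,v$ are independent, that $s,t$
are independent, that
\[\cl{u_1}\subseteq\cl u,\qquad\cl{v_1}\subseteq\cl v,\qquad
\cl\alpha\subseteq\cl s,\qquad\cl\beta\subseteq\cl t,\]
and that $\alpha+v=\beta+v_1$.
\begin{enumerate}
\item If $G=\Gm$, then $\alpha^n\in\kappa(s^{1/n})$ for some $n\ge1$.
\item If $G=\Ga$ and $p=1$, then $\alpha\in\kappa(s)$.
\item If $G$ is elliptic, then $n\alpha\in\End(G)s$ for some $n\ge1$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof.} Choose representatives in $G(\Omega)$ for which
the three equalities hold exactly. The proof has three steps.

\noindent{\sl Descent.} Let $R$ be the compositum of $\cl u$ and
$\cl v$. It is a perfect field, over which $s,t,v,v_1$ are rational.
Every $\gamma\in\Aut(\Omega/R)$ preserves $\cl s$ and $\cl t$, and
fixes $\alpha-\beta$. Therefore
\[\gamma\alpha-\alpha=\gamma\beta-\beta\in G(\cl s\cap\cl t)=G(\kappa).\]
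It follows that $\gamma\mapsto\gamma\alpha-\alpha$ is a homomorphism.
Its image is finite, say of order $N$, because $\alpha$ is algebraic
over $R$. Then $N\alpha$ is fixed by every $\gamma$, and so the finite
extension $L=\kappa(s,N\alpha)$ of $\kappa(s)$ is contained in $R$.

\noindent{\sl Lifting translations.} Let $\Gamma$ be the smooth
projective curve with function field $L$. Since $L\subset R$, there are
curves $U,V$ with $\kappa(u)\subseteq\kappa(U)\subset\cl u$ and
$\kappa(v)\subseteq\kappa(V)\subset\cl v$, and a rational map
$\pi:U\times V\dashrightarrow\Gamma$ with $s\circ\pi=u-v$. For all but
finitely many $b\in V(\kappa)$, the restriction of $\pi$ to
$U\times\{b\}$ is defined, and gives a $\kappa$-embedding
\[j_b:L\to\kappa(U),\qquad j_b(s)=u-v(b).\]
Its image lies between $\kappa(u)$ and $\kappa(U)$. There are only
finitely many such intermediate fields: their maximal separable
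subextensions are finite in number, and the function field of a curve
over $\kappa$ has at most one purely inseparable extension of each
degree. So infinitely many points $b$, with distinct values $v(b)$,
give the same image. The maps $j_b^{-1}j_{b'}$ are then infinitely many
automorphisms of $\Gamma$, which act on $s$ by distinct translations.

\noindent{\sl The three groups.} If $G=\Gm$, these automorphisms
preserve the finite set of zeros and poles of $s$. This forces $\Gamma$
to be rational, and the set to have two elements. Thus
$L=\kappa(s^{1/m})$ for some $m\ge1$, and we take $n=mN$. If $G=\Ga$
and $p=1$, the finite set of branch values of $s$ in $\kappa$ is
invariant under a non zero translation. So it is empty, and
$L=\kappa(s)$ by the Hurwitz formula. If $G$ is elliptic, then $\Gamma$
has genus one. Up to translations, $s:\Gamma\to G$ is an isogeny and
$N\alpha:\Gamma\to G$ is a homomorphism, and we conclude by means of
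the dual isogeny of $s$. \qed

\subsection{Uniqueness}
Given a field embedding $\iota:K\to\kappa$, an {\em
$\iota$-derivation} is an additive map $\partial:K\to\Omega/\kappa$
with $\partial(xy)=\iota(x)\partial y+\iota(y)\partial x$.

\begin{thm}\label{Thm_Stein} Let $\theta:K^*\to M_G$ be a
non-degenerate Steinberg map. Then one of the following holds.
\begin{enumerate}
\item $G=\Gm$, and $\theta(x)=\sigma(x)^r$ for a field embedding
$\sigma:K\to\Omega$ and some $r\in\Q^*$.
\item $G=\Ga$, the characteristic is zero, and
$\theta(x)=\iota(x)^{-1}\partial x$ for a field embedding
$\iota:K\to\kappa$ and an $\iota$-derivation $\partial$.
\end{enumerate}
\end{thm}

We separate one step of the proof, since it is used again in Section
\ref{Sect_Milnor}.

\begin{lem}\label{Lem_Fermat} Let $\theta:K^*\to\Omega^*/\kappa^*$ be a
homomorphism with kernel $k^*$. Assume that for every $x\notin k$ there
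is $n\ge1$ with
\begin{equation}\label{Eq_Radical}
\theta(1-x)^n\in\kappa\big(\theta(x)^{1/n}\big).
\end{equation}
Then $E(x):=E(\theta(x),\theta(1-x))$ is non empty for every
$x\notin k$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{Lem_Fermat}.} Put $u=\theta(x)$ and
$u_1=\theta(1-x)$. Choose $n$ for which (\ref{Eq_Radical}) holds both
at $x$ and at $1-x$, and let $L=\kappa(u^n,u_1^n)$. Then
$\kappa(u^n)\subseteq L\subseteq\kappa(u^{1/n})$. By L\"uroth's theorem
$L$ is rational. The function $u^n$ has only one zero and one pole as
an element of $\kappa(u^{1/n})$, hence also as an element of $L$. So
$L=\kappa(u^r)$ for some $r\in\Q^*$, and by symmetry
$L=\kappa(u_1^{r_1})$ for some $r_1\in\Q^*$. The same argument, applied
to $1/x$, gives $\rho,\rho_1\in\Q^*$ with
\[\kappa(u^\rho)=\kappa\big((u_1/u)^{\rho_1}\big).\]

Both fields lie in $\kappa(z)$, where $z=u^{1/m}$ for a suitable $m$.
The function $(u_1/u)^{\rho_1}$ is fractional linear in $u^\rho$, and
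it is not a constant multiple of $u^{\pm\rho}$. It is therefore finite
and non zero at one of the places $z=0$, $z=\infty$. Call this place
$P$. Extending the order at $P$ to rational powers, we see that $u$ and
$u_1$ have the same non zero order. Change the signs of $r,r_1$ so that
$u^r$ and $u_1^{r_1}$ have a pole at $P$. Two generators of $L$ with a
common pole are affinely related, so $u_1^{r_1}=au^r+b$ with
$a,b\in\kappa$. Comparing orders at $P$ gives $r_1=r$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{Thm_Stein}.} By Lemma
\ref{Lem_Subfield}, every element of $K\setminus k$ is a quotient $x/y$
with $\theta(x),\theta(y)$ independent. So the conclusion of
Proposition \ref{Prop_FE} holds for
$(s,\alpha)=(\theta(x),\theta(1-x))$, for every $x\notin k$.

\noindent{\sl Elliptic curves.} Here $M_G$ is a module over
$D=\End(G)\otimes\Q$, and $\dim_\Q D\le4$. Fix $x\notin k$. The first
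item of Lemma \ref{Lem_Subfield} applies to $W=D\,\theta(x)$, so
$\theta$ embeds $k(x)^*/k^*$ in $W$. This is impossible, as
$k(x)^*/k^*$ is free of infinite rank.

\noindent{\sl The additive group.} Since $K^*/k^*$ is torsion free,
$p=1$. Put $u=\theta(x)$ and $u_1=\theta(1-x)$. Applying Proposition
\ref{Prop_FE} at $x$ and at $1-x$ we get $\kappa(u_1)=\kappa(u)$.
Replacing $x$ by $1/x$ we get $\kappa(u_1-u)=\kappa(u)$. Thus $u_1$ and
$u_1-u$ are both fractional linear in $u$. The pole of $u_1$ must then
be at $u=\infty$, since otherwise $u_1-u$ would have two poles. Hence
$u_1\in\kappa u$ in $\Omega/\kappa$. Let $A=\kappa\oplus\Omega/\kappa$
be the algebra in which the second summand is an ideal of square zero.
The map $x\mapsto(1,\theta(x))$ satisfies the assumptions of Lemma
\ref{Lem_FTPG}. The two components of the resulting ring homomorphism
$K\to A$ are $\iota$ and $\partial$.

\noindent{\sl The multiplicative group.} By Lemmas \ref{Lem_Exp} and
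\ref{Lem_Fermat}, each $E(x)$ is a coset of $p^\Z$. Clearly
$E(1/x)=E(x)$. We claim that $E(x)$ does not depend on $x$. Let
$\theta(x),\theta(y)$ be independent, use the notation (\ref{Eq_Six}),
and put $s=u/v$, $t=u_1/v_1$. Take $r\in E(x)$, and a valuation of
$\cl{u,v}$ which is trivial on $\cl v$ and positive on $u^r$. Its
residue field is $\cl v$.

Since $u_1^r=au^r+b$ with $a,b\in\kappa^*$, the element $u_1$ is a unit
with residue in $\kappa$. So $t$ is a unit with transcendental residue,
and the residue map restricts to a $\kappa$-embedding of $\cl t$. In
particular $\beta$ is a unit, and so is $\alpha=\beta v_1/v$. The
valuation is not trivial on $\cl s$, so the residue of $\alpha$ is in
$\kappa$. Thus, up to constants, the residues of $t$ and $\beta$ are
$1/v_1$ and $v/v_1$. Therefore
\[E\Big(\frac{1-x}{1-y}\Big)=E(t,\beta)=E(1/v_1,v/v_1)=E(y).\]
Interchanging $x$ and $y$ inverts the fraction on the left, so
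$E(x)=E(y)$. The claim follows by the second item of Lemma
\ref{Lem_Subfield}. For $r$ in the common coset, Lemma \ref{Lem_FTPG}
applies to $\theta^r$ with $A=\Omega$, and $\theta=\sigma^{1/r}$. \qed

\section{Background on lattices of subfields}\label{Sect_Back}
\subsection{Points and lines}
The set $\Lat(K/k)=\{\cl S:S\subseteq K\}$, ordered by inclusion, is a
complete lattice. The infimum is the intersection, and the supremum of
the fields $F_j$ is $\cl{\bigcup F_j}$. The {\em rank} of $F$ is its
transcendence degree over $k$, and the rank of a family is the rank of
its supremum. Elements of rank one and two are called {\em points} and
{\em lines}. The points are the fields $\cl x$ with $x\notin k$, and
every $F$ is the supremum of the points below it. When finite, the rank
of $F$ is the maximal length of a chain from $k$ to $F$. So an order
isomorphism preserves infima, suprema and finite ranks. We call
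elements of $K$ {\em independent} if they are algebraically independent
over $k$.

\begin{lem}\label{Lem_Cover} The field $K$ is not a finite union of
proper members of $\Lat(K/k)$.
\end{lem}
\noindent{\bf Proof.} If $x\notin F$, then no positive power of $x$ is
in $F$. So a proper member spans a proper subspace of
$(K^*/k^*)\otimes\Q$. Take a vector outside finitely many such
subspaces, and clear its denominator. \qed

\begin{lem}\label{Lem_Bar} For $F\in\Lat(K/k)$, let $\overline F$ be
its algebraic closure in a fixed algebraic closure $\overline K$. The
map $F\mapsto\overline F$, from $\Lat(K/k)$ to
$\Lat(\overline K/\overline k)$, preserves ranks, suprema and
intersections, and $\overline F\cap K^i=F^i$.
\end{lem}
\noindent{\bf Proof.} Only intersections need an argument. If
$a\in\overline F$, the coefficients of its minimal polynomial over $K$
are algebraic over $F$, so they lie in $F$. Hence an element of
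$\bigcap\overline{F_j}$ is algebraic over $\bigcap F_j$. \qed

Two lines in a plane need not meet; see \cite{AR} for this phenomenon.
We will use the following instance.

\begin{lem}\label{Lem_Skew} If $x,y,z$ are independent, then
$\cl{y,z}\cap\cl{x+y,xz}=k$.
\end{lem}
\noindent{\bf Proof.} Put $a=x+y$ and $b=xz$. Over
$A=\overline{k(a,b)}$, the point $(y,z)$ is generic on the conic
$(a-Y)Z=b$. Suppose that $f\notin k$ lies in the intersection, and put
$B=\overline{k(f)}\subset A$. Then $(y,z)$ satisfies an irreducible
polynomial over $B$. It stays irreducible over $A$, so it is
proportional to $(a-Y)Z-b$. Hence $a,b\in B$, although $a,b$ are
independent. \qed

\subsection{The group configuration}
We quote Hrushovski's group configuration theorem in the case of
algebraically closed fields, see \cite[Section 2]{EH1}.

\begin{thm}\label{Thm_GC} Let $P_1,P_2,P_3$ be points of
$\Lat(\Omega/\kappa)$ which are not collinear. For $i<j$, let $Q_{ij}$
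be a third point on the line through $P_i$ and $P_j$, and assume that
$Q_{12},Q_{13},Q_{23}$ are collinear. Then there are a connected one
dimensional algebraic group $H$ over $\kappa$, and
$a_1,a_2,a_3\in M_H$, such that $P_i=\cl{a_i}$ and
$Q_{ij}=\cl{a_i-a_j}$.
\end{thm}

Together with Lemma \ref{Lem_Coset}, this theorem is used in \cite{EH1}
to coordinatize the projective planes contained in
$\Lat(\Omega/\kappa)$; see \cite{BB} for a generalization. We use the
same two tools to coordinatize the image of all of $K^*$ at once.

\section{The lattice of a field extension}\label{Sect_Main}
\subsection{Introduction}
We now come to the main results. The first concerns bijections. As
always, $k'$ is assumed to be algebraically closed in $K'$.

\begin{thm}\label{Thm_Bij} Let $\trdeg(K/k)\ge3$, and let
$\Phi:\Lat(K/k)\to\Lat(K'/k')$ be an order isomorphism. Then there is a
field isomorphism $\sigma:K^i\to K'^{\,i}$ such that
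\[\sigma(F^i)=\Phi(F)^i\qquad\text{for all }F\in\Lat(K/k).\]
It is unique up to a Frobenius power.
\end{thm}

The second concerns maps which are defined only on points, and need not
be onto. We call such a map an {\em embedding} if it preserves the rank
of every family of at most three points.

\begin{thm}\label{Thm_Inj} Let $\trdeg(K/k)\ge3$, and let $\Phi$ be an
embedding of the points of $\Lat(K/k)$ in the points of
$\Lat(\Omega/\kappa)$. Then one of the following holds.
\begin{enumerate}
\item There is a field embedding $\sigma:K\to\Omega$ with
$\sigma^{-1}(\kappa)=k$, such that $\Phi\cl x=\cl{\sigma x}$ for all
$x\notin k$. It is unique up to a Frobenius power.
\item The characteristic is zero, and there are a field embedding
$\iota:K\to\kappa$ and an $\iota$-derivation $\partial$ with kernel
$k$, such that $\Phi\cl x=\cl{\partial x}$ for all $x\notin k$.
\end{enumerate}
\end{thm}

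\begin{exm} The second type does occur. Let $x_1,\dots,x_n$ be a
transcendence basis of $K/k$, in characteristic zero. Take
$\kappa=\overline K$, let $\Omega$ be the algebraic closure of
$\kappa(t_1,\dots,t_n)$, and put
$\partial f=\sum_j(\partial f/\partial x_j)\,t_j$. By the Jacobian
criterion, $\cl f\mapsto\cl{\partial f}$ is an embedding. This is the
classical linear representation of algebraic matroids \cite{Ing}.
\end{exm}

\subsection{The injective case}
\noindent{\bf Proof of Theorem \ref{Thm_Inj}.} For independent
$x,y,z\in K$, the images of the six points
\[\cl x,\quad\cl y,\quad\cl z,\quad\cl{x/y},\quad\cl{x/z},\quad\cl{y/z}\]
satisfy the assumptions of Theorem \ref{Thm_GC}. Apply it to one such
triple, and let $G$ be the group obtained. For independent $x,y\in K$,
and $a,b\in M_G$, write $(x,a)\lk(y,b)$ if
\[\cl a=\Phi\cl x,\qquad\cl b=\Phi\cl y,\qquad\cl{a-b}=\Phi\cl{x/y}.\]
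This symmetric relation defines a graph with at least one edge.

\noindent{\sl Local properties.} We need three facts.
\begin{enumerate}
\item[(a)] If $(x,a)\lk(y,b)$ and $(x,a)\lk(y,b')$, then $b=b'$.
\item[(b)] If $(x,a)\lk(y,b)$ and $(x,a')\lk(y,b')$, then
$a'=\varphi a$ and $b'=\varphi b$ for a quasi-isogeny $\varphi$.
\item[(c)] If $(x,a)\lk(y,b)$ and $z\notin\cl{x,y}$, then there is $c$
with $(x,a)\lk(z,c)$ and $(y,b)\lk(z,c)$.
\end{enumerate}
For (a), note that $b-b'$ is rational over
$\Phi\cl y\cap\Phi\cl{x/y}=\kappa$. Fact (b) is Lemma \ref{Lem_Coset}.
For (c), let $H,a_1,a_2,a_3$ be given by Theorem \ref{Thm_GC} for the
triple $x,y,z$. Lemma \ref{Lem_Coset} gives a quasi-isogeny
$\varphi:M_H\to M_G$ with $\varphi a_1=a$ and $\varphi a_2=b$, and we
take $c=\varphi a_3$.

\noindent{\sl Gluing.} Fix a connected component $\mathcal C$ of the
graph which contains an edge. Consider a path
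$(x_0,a_0)\lk\dots\lk(x_m,a_m)$ with $x_m=x_0$. By Lemma
\ref{Lem_Cover}, and since $\trdeg(K/k)\ge3$, some $z$ lies on none of
the lines $\cl{x_j,x_{j+1}}$. By (c) and (a), a single vertex $(z,c)$
is adjacent to all the vertices of the path. Then (a) gives $a_m=a_0$.
So $\mathcal C$ has at most one vertex over each $x$.

Next let $(x,a)\in\mathcal C$, and let $y$ be independent of $x$. Take
a neighbor $(x',a')$ of $(x,a)$, and $z\notin\cl{x,x'}\cup\cl{x,y}$.
Applying (c) twice, we find a neighbor of $(x,a)$ over $z$, and then
one over $y$. Any two elements of $K\setminus k$ are independent of a
common third one. Hence $\mathcal C$ is the graph of a function
$\theta:K\setminus k\to M_G$, and
\[(x,\theta(x))\lk(y,\theta(y))\qquad\text{for all independent }x,y.\]

\noindent{\sl Multiplicativity.} Fix $z\notin k$, and for
$x\notin\cl z$ put $\theta_z(x)=\theta(xz)-\theta(z)$. If $x,y,z$ are
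independent, then $(x,\theta_z(x))\lk(y,\theta_z(y))$. By (b), there is
a quasi-isogeny $\varphi_z$ such that $\theta_z=\varphi_z\theta$ at one
element $x\notin\cl z$. Quasi-isogenies preserve the relation $\lk$, so
by (a) this equality passes from $x$ to every $y\notin\cl{x,z}$. In two
such steps it reaches all of $K\setminus\cl z$. Thus, for independent
$x,z$,
\[\varphi_z\theta(x)+\theta(z)=\theta(xz)=\theta(x)+\varphi_x\theta(z).\]
The element $\varphi_z\theta(x)-\theta(x)$ is therefore rational over
$\Phi\cl x\cap\Phi\cl z=\kappa$, so it is zero. We get
$\theta(xz)=\theta(x)+\theta(z)$.

Put $\theta=0$ on $k^*$. For $c\in k^*$ and independent $x,y$ we have
$(cx,\theta(x))\lk(y,\theta(y))$, so $\theta(cx)=\theta(x)$ by (a). If
$x,y\in K^*$ are not independent, take $z\notin\cl{x,y}$. Then
\[\theta(xy)+\theta(z)=\theta(xyz)=\theta(x)+\theta(yz)
=\theta(x)+\theta(y)+\theta(z).\]
So $\theta$ is a homomorphism with kernel $k^*$. Since
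$\cl{\theta(x)}=\Phi\cl x$ and $\cl{1-x}=\cl x$, it is a non-degenerate
Steinberg map. Theorem \ref{Thm_Stein} now gives the two types.

\noindent{\sl Uniqueness.} Suppose that $\sigma_1$ and $\sigma_2$ both
induce $\Phi$. For independent $x,y$, Lemma \ref{Lem_Coset} gives
$e\in\Q^*$ with $\sigma_2x=(\sigma_1x)^e$ and $\sigma_2y=(\sigma_1y)^e$
in $\Omega^*/\kappa^*$. The exponent is thus the same for all elements
of $K\setminus k$, and Corollary \ref{Cor_Frob} applies. \qed

\subsection{The bijective case}
\noindent{\bf Proof of Theorem \ref{Thm_Bij}.} Let
$\Omega=\overline{K'}$, $\kappa=\overline{k'}$, and
$\Psi(F)=\overline{\Phi(F)}$. By Lemma \ref{Lem_Bar}, the map $\Psi$
preserves intersections, and its restriction to points is an embedding.
Suppose that this embedding is of the second type. For independent
$x,y,z$, the element
\[\iota(z)\,\partial(x+y)-\partial(xz)
=\iota(z)\,\partial y-\iota(x)\,\partial z\]
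of $\Omega/\kappa$ is not zero. It lies both in $\Psi\cl{x+y,xz}$ and
in $\Psi\cl{y,z}$, which contradicts Lemma \ref{Lem_Skew}. So on points
$\Psi$ is induced by a field embedding $\sigma:K\to\Omega$, unique up
to a Frobenius power.

Every $\gamma\in\Aut(\Omega/K')$ preserves $\kappa$ and all the fields
$\Psi(F)$. By uniqueness, $\gamma\sigma=\sigma^q$ for some $q\in p^\Z$.
For $x\notin k$, the element $\sigma x$ is transcendental over $\kappa$
and has a finite orbit under $\gamma$, so $q=1$. Hence
$\sigma(K)\subseteq K'^{\,i}$, and $\sigma$ extends to
$K^i\to K'^{\,i}$. For every $F$ we have
\[\sigma(F^i)\subseteq\Psi(F)\cap K'^{\,i}=\Phi(F)^i.\]
In the same way, $\Phi^{-1}$ gives $\sigma':K'^{\,i}\to K^i$. The
composition $\sigma\sigma'$ induces the same map on points as the
inclusion $K'\subseteq\Omega$, so it is a Frobenius power. Therefore
$\Phi(F)^i=\sigma\sigma'(\Phi(F)^i)\subseteq\sigma(F^i)$. Taking $F=K$
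shows that $\sigma$ is onto. \qed

\section{Rational Milnor $K$-theory}\label{Sect_Milnor}
\subsection{Introduction}
In this section $k$ and $k'$ are the algebraic closures of the prime
fields in $K$ and $K'$. We write $K^*_\Q=K^*\otimes\Q$, and note that
this space does not change when $K$ is replaced by $K^i$. The space
$K^M_2(K)\otimes\Q$ is the quotient of $K^*_\Q\otimes K^*_\Q$ by the
span of the tensors $x\otimes(1-x)$. The class of $a\otimes b$ in it is
the symbol $\{a,b\}$, which is antisymmetric. The {\em Kronecker
dimension} of $K$ is $\trdeg(K/k)$ in positive characteristic, and
$\trdeg(K/k)+1$ in characteristic zero.

\begin{thm}\label{Thm_Milnor} Let $K$ be a field of Kronecker dimension
at least two, and let $K'$ be any field. Let
$\theta:K^*_\Q\to K'^{\,*}_\Q$ be a linear bijection such that
\[\{a,b\}=0\quad\Longleftrightarrow\quad\{\theta a,\theta b\}=0.\]
Then there are a field isomorphism $\sigma:K^i\to K'^{\,i}$ and
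$r\in\Q^*$ such that $\theta(x)=\sigma(x)^r$ for all $x\in K^*$. In
particular, the graded ring $K^M_*(K)\otimes\Q$ determines $K^i$.
\end{thm}

\begin{rem}\label{Rem_Torsion} The group $K_2$ of a finite or global
field is torsion \cite{Gar}, \cite{BaT}. Passing to direct limits, all
the symbols vanish in Kronecker dimension at most one. So the bound
cannot be lowered. For example, all global fields have isomorphic rings
$K^M_*\otimes\Q$.
\end{rem}

\subsection{The constants}
Let $w$ be a valuation of a field $K$, with values in $\Q$ and residue
field $\mathfrak k$. Extend the residue map on units to a linear map
$\ell:K^*_\Q\to\mathfrak k^*_\Q$, and write the target additively. The
{\em tame symbol} $w(a)\ell(b)-w(b)\ell(a)$ vanishes on all pairs
$x,1-x$. Therefore
\begin{equation}\label{Eq_Tame}
\{a,b\}=0\quad\Longrightarrow\quad w(a)\ell(b)=w(b)\ell(a).
\end{equation}
If $b$ is transcendental over a subfield, there is such a valuation
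which is trivial on the subfield and positive on $b$: complete $b$ to a
transcendence basis, and extend the $b$-adic valuation. From
(\ref{Eq_Tame}) we obtain two facts.
\begin{enumerate}
\item[(A)] If $a\in K^*$ is not a root of unity, and $b$ is
transcendental over $k(a)$, then $\{a,b\}\neq0$.
\item[(B)] In characteristic zero, $\{1+x,1-x\}\ne0$ for every
$x\notin k$. Indeed, if $w$ is trivial on $k$ and $w(1-x)>0$, then
$1+x$ has residue $2$.
\end{enumerate}

\begin{lem}\label{Lem_Const} Under the assumptions of Theorem
\ref{Thm_Milnor}, the field $K'$ has Kronecker dimension at least two,
it has characteristic zero exactly when $K$ does, and
$\theta(k^*_\Q)=k'^{\,*}_\Q$.
\end{lem}
\noindent{\bf Proof.} By (A), some symbol of $K$ is not zero, so the
first claim follows from Remark \ref{Rem_Torsion}. Call a non trivial
$a\in K^*_\Q$ {\em flat} if $\{a,b\}=\{a,b'\}=0$ implies $\{b,b'\}=0$.
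This notion is preserved by $\theta$. In positive characteristic, (A)
and Remark \ref{Rem_Torsion} show that a symbol vanishes exactly when
its entries are algebraically dependent. So every non trivial element
is flat. In characteristic zero, the same two facts show that the non
trivial elements of $k^*_\Q$ are flat. No other element is flat, by (B)
and since $\{x,1+x\}=\{x,1-x\}=0$. The remaining claims follow. \qed

\subsection{Transcendence degree one}
For curves over number fields there are no two independent elements,
and Theorem \ref{Thm_Stein} does not apply. We will let a constant of
large height play the part of the second variable. In this subsection
$\kappa=\overline\Q$, and heights are absolute logarithmic Weil
heights. We identify $\Omega^*_\Q$ with $\Omega^*$ modulo roots of
unity.

\begin{prop}\label{Prop_Arith} Let $K\neq k$ be of characteristic zero,
and let $\trdeg(\Omega/\kappa)=1$. Let $\theta:K^*_\Q\to\Omega^*_\Q$ be
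an injective linear map with $\theta^{-1}(\kappa^*_\Q)=k^*_\Q$, such
that $\{\theta(x),\theta(1-x)\}=0$ for all $x\notin k$. Then there are
a field embedding $\sigma:K\to\Omega$ and $r\in\Q^*$ such that
$\theta(x)=\sigma(x)^r$ in $\Omega^*/\kappa^*$, for all $x\in K^*$.
\end{prop}

The proof uses an elementary bounded height statement, in the spirit of
\cite{BMZ}.

\begin{lem}\label{Lem_Height} Let $Y,Z\subset\Gm^n$ be closed
irreducible curves over $\kappa$. If the points of $Y\cap\zeta Z$ have
unbounded height as $\zeta$ runs over the torsion points, then
$Y=\zeta Z$ for some torsion point $\zeta$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{Lem_Height}.} Suppose that all the
sets $Y\cap\zeta Z$ are finite. Let $\pi(y,z)=y/z$ on $Y\times Z$, and
let $T$ be the preimage of the torsion points. We show, by induction on
the dimension of a closed irreducible $S\subseteq Y\times Z$, that the
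height is bounded on $S\cap T$. If $S$ meets $T$, then $\pi|_S$ has a
finite non empty fiber, so it is generically finite. Each coordinate on
$S$ then satisfies a polynomial equation whose coefficients are
polynomials in $\pi$, the leading one being non zero on $S$. On $T$
these coefficients have bounded height. This bounds the height at the
points of $S\cap T$ where no leading coefficient vanishes, and the
other points lie in a proper closed subset of $S$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{Prop_Arith}.} For $x\notin k$,
let $W_x\subset\Gm^2$ be the locus over $\kappa$ of a representative of
$(\theta(x),\theta(1-x))$. It is a curve, defined up to a torsion
translation. Its coordinates are multiplicatively independent modulo
constants. Put $C=\{2^n:n\ge2\}$.

\noindent{\sl Special points.} We claim that for all $c\in C$, with at
most one exception, some point of $W_x(\kappa)$ represents
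$(\theta(c),\theta(1-c))$. Let $w$ be a non trivial $\Q$-valued
valuation of $\Omega$ which is trivial on $\kappa$. Its residue field
is $\kappa$. For distinct $i,j\in\Q$ put
\[\nu_i=w(\theta(x-i)),\qquad\ell_i=\ell(\theta(x-i)),\qquad
\delta_{ij}=\theta(i-j)\in\kappa^*_\Q.\]
Apply (\ref{Eq_Tame}) to the images of $\frac{x-i}{j-i}$ and
$\frac{j-x}{j-i}$, whose sum is $1$. In additive notation,
\begin{equation}\label{Eq_Nu}
\nu_i\ell_j-\nu_j\ell_i=(\nu_i-\nu_j)\delta_{ij}.
\end{equation}
Multiply the equations for $(0,1),(1,c),(c,0)$ by $\nu_c,\nu_0,\nu_1$
respectively, and add. Since $\delta_{01}=0$, we get
\[\nu_0(\nu_1-\nu_c)\delta_{1c}+\nu_1(\nu_c-\nu_0)\delta_{0c}=0.\]
For $c\in C$ the numbers $c$ and $c-1$ are multiplicatively
independent, so both coefficients vanish. Hence, unless
$\nu_0=\nu_1=0$, the value $\nu_c$ is the same for all $c\in C$.

Now let $c\ne d$ be in $C$. Since $\theta(\frac{x-c}{x-d})$ is not
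constant, there is $w$ with $\nu_c\neq\nu_d$. Then $\nu_0=\nu_1=0$, and
one of $\nu_c,\nu_d$, say $\nu_c$, is not zero. By (\ref{Eq_Nu}),
$\ell_0=\delta_{0c}$ and $\ell_1=\delta_{1c}$. So the reduction at $w$
of the generic point of $W_x$ represents $(\theta(c),\theta(1-c))$.
This proves the claim.

The height of $\theta(2^n)=\theta(2)^n$ tends to infinity. By Lemma
\ref{Lem_Height}, all the curves $W_x$ are therefore torsion translates
of one curve $W$.

\noindent{\sl A second variable.} Consider the map
\[\Sigma:W^3\to\Gm^3,\qquad
\Sigma\big((u,u_1),(s,\alpha),(t,\beta)\big)
=\Big(\frac us,\frac{u_1}t,\frac\alpha\beta\Big).\]
The slope $\lambda=d\log u_1/d\log u$ is not constant on $W$.
Otherwise, taking residues at a zero of $u$ would show that it is
rational, and $u_1/u^\lambda$ would be constant. In logarithmic
coordinates the Jacobian of $\Sigma$ is
$\pm(\lambda(s,\alpha)-\lambda(u,u_1)\lambda(t,\beta))$, which is thus
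not identically zero. So $\Sigma$ is generically finite, and the
constructible set $Z$ of points with an infinite fiber has dimension at
most one. Let $Y$ be the curve $\{(v,v_1,v_1/v):(v,v_1)\in W\}$.

Fix $x\notin k$. For all $c\in C$ but at most one, choose
$(v,v_1)\in W(\kappa)$ representing $(\theta(c),\theta(1-c))$. Choose
also three points of $W(\Omega)$ representing
$(\theta(z),\theta(1-z))$, for $z=x$, $z=\frac xc$ and
$z=\frac{1-x}{1-c}$. By (\ref{Eq_Id}) with $y=c$, the map $\Sigma$
sends this triple to a torsion translate of $(v,v_1,v_1/v)$. The image
is rational over $\kappa$ and the triple is not, so the image is in
$Z$. By Lemma \ref{Lem_Height}, applied to the components of the
closure of $Z$, the set $Z$ contains all but finitely many points of a
torsion translate $\zeta Y$.

Pass to a large algebraically closed field. Take $(v,v_1)$ generic on
$W$, and a generic point of a positive dimensional component of the
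fiber of $\Sigma$ over $\zeta\cdot(v,v_1,v_1/v)$. On a fiber, $u$
determines the other coordinates up to finitely many choices. So $u,v$
are independent, and modulo $\kappa^*$ we have
\[s=u/v,\qquad t=u_1/v_1,\qquad\alpha v=\beta v_1.\]
If $t$ were in $\cl s$, Lemma \ref{Lem_Coset} would make $u_1$ a
rational power of $u$, which it is not. So $s,t$ are independent, and
Proposition \ref{Prop_FE} gives $\alpha^n\in\kappa(s^{1/n})$ for some
$n$.

\noindent{\sl Conclusion.} The point $(s,\alpha)$ is generic on $W$,
and every $W_x$ is a translate of $W$. Hence (\ref{Eq_Radical}) holds
for all $x\notin k$, and the set $E(x)$ does not depend on $x$. It is
non empty by Lemma \ref{Lem_Fermat}. For $r$ in this set, Lemma
\ref{Lem_FTPG} applies to $\theta^r$. \qed

\subsection{Completing the proof}
\noindent{\bf Proof of Theorem \ref{Thm_Milnor}.} Let
$\Omega=\overline{K'}$ and $\kappa=\overline{k'}$. By Lemma
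\ref{Lem_Const} and (A), the map $K^*\to\Omega^*/\kappa^*$ induced by
$\theta$ is a Steinberg map. If $\trdeg(K'/k')\ge2$ it is
non-degenerate, and we apply Theorem \ref{Thm_Stein}. Otherwise both
fields have characteristic zero and $\trdeg(K'/k')=1$, and we apply
Proposition \ref{Prop_Arith}. In both cases $\theta(x)=\sigma(x)^r$
modulo $\kappa^*$, for a field embedding $\sigma:K\to\Omega$ and some
$r\in\Q^*$.

For $\gamma\in\Aut(\Omega/K')$, the embeddings $\gamma\sigma$ and
$\sigma$ agree modulo $\kappa^*$, so they are equal by Corollary
\ref{Cor_Frob}. Thus $\sigma$ extends to an embedding
$K^i\to K'^{\,i}$. Likewise $\theta^{-1}$ gives
$\sigma':K'^{\,i}\to K^i$ and an exponent $r'$. For $x\in K'^{\,*}$ we
have $\sigma\sigma'(x)^{rr'}=x$ modulo $\kappa^*$. By Corollary
\ref{Cor_Frob}, $\sigma\sigma'$ is a Frobenius power, and so $\sigma$
is onto $K'^{\,i}$.

It remains to remove the constants. Write
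$\theta(x)=\sigma(x)^r\chi(x)$, where $\chi:K^*\to k'^{\,*}_\Q$ is a
homomorphism. In positive characteristic $k'^{\,*}_\Q$ is trivial. In
characteristic zero let $x\notin k$, and take a $\Q$-valued valuation
$w$ of $K'$ which is trivial on $k'$ and positive on $1-\sigma x$. Then
$\theta(x)$ is a unit with residue $\chi(x)$, while
$w(\theta(1-x))\ne0$. By (\ref{Eq_Tame}), $\chi(x)$ is trivial. Since
$K\setminus k$ generates $K^*$, the proof is complete. \qed

\end{document}
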